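\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\cN{\mathcal{N}}
\def\e{\epsilon}
\def\ii{\mathrm{i}}

\begin{document}

\title{Uniqueness in law for stochastic wave equations with nondegenerate noise coefficients of arbitrary H\"older exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove uniqueness in law for systems of stochastic wave equations on the line and on the circle, driven by multiplicative space-time white noise, when the noise coefficient is nondegenerate and H\"older continuous of any positive order. A logarithmic Dini condition is enough, and the drift need only be measurable. The earlier result for H\"older coefficients required an exponent above $3/4$. The theorem also applies to It\^o equations driven by the Brownian sheet. Its proof uses a coupling by change of measure which succeeds on a hyperbola instead of at a fixed time. We also show that uniform ellipticity alone does not give uniqueness, even for a scalar equation.
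\end{abstract}

\section{Introduction}\label{sec-1}

The stochastic wave equation describes a string exposed to random impacts \cite{Cab}, and it is one of the basic examples of a stochastic partial differential equation \cite{Wal}. In characteristic coordinates it becomes the It\^o equation with two time parameters. For Lipschitz coefficients its well-posedness is classical \cite{Cai,CaNu,Wal}. For continuous coefficients, weak solutions can be constructed by compactness, see for instance \cite{Yeh}.

Much less is known about their uniqueness. For an ordinary stochastic differential equation, nondegeneracy of the noise makes up for the lack of smoothness and determines the law of the solution \cite{StVa}. We ask whether the same holds for the system
\begin{align}\label{swe}
\frac12\Big(\frac{\partial^2u}{\partial t^2}-\frac{\partial^2u}{\partial x^2}\Big)(t,x)
=b(t,x,u(t,x))+\sigma(t,x,u(t,x))\dot W(t,x),\quad (t,x)\in\cO .
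\end{align}
Here $u$ and $b$ take values in $\R^d$, $\sigma$ is a $d\times d$ matrix, and $\dot W$ is an $\R^d$-valued space-time white noise. The factor $\frac12$ is only a normalization. The domain $\cO$ is the half-plane $[0,\infty)\times\R$, the cylinder $[0,\infty)\times\R/\Z$, or the cone $\{|x|\le t\}$. A typical example is $d=1$, $\sigma(u)=1+|u|^\beta$ with $\beta\in(0,1)$.

For the heat equation this question has been studied in depth. Mytnik and Perkins \cite{MyPe} proved pathwise uniqueness for $\beta$-H\"older coefficients with $\beta>3/4$, and below $3/4$ uniqueness can fail if $\sigma$ vanishes \cite{MuMyPe}. Nondegenerate coefficients depending nonlocally on the solution were treated in \cite{BaPe12}. For nondegenerate pointwise coefficients, Han obtained uniqueness in law for $\beta>3/4$ \cite{Han22} by the generalized coupling of Kulik and Scheutzow \cite{KuSc}. He recently reached $\beta>2/3$ \cite{Han26a} and then every $\beta>0$ \cite{Han26b}.

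The wave equation has neither a smoothing semigroup nor a comparison principle. Its uniqueness problem motivated the study of second order stochastic differential equations in \cite{GLMNS}. The best result known to us is again due to Han \cite{Han24}. It gives uniqueness in law for nondegenerate $\sigma$ and $\beta>3/4$, for a string with fixed ends and in a more general Hilbert space framework.

The main goal of this paper is to remove the restriction on $\beta$ on the three domains above. We prove uniqueness in law as soon as $\sigma$ is nondegenerate and has a modulus of continuity $\omega$ in $u$ with
\begin{align}\label{dini}
\int_0^1\omega(r)\Big(\log\frac1r\Big)^2\,\frac{dr}{r}<\infty .
\end{align}
We also prove that the law depends in a Lipschitz way on $\sigma\sigma^*$. Reflecting boundary conditions are not treated, see Remark \ref{rem-bc}.

Our starting point is coupling by change of measure \cite{ArThWa,Wan}, in the form used by Gouden\`ege and Xie \cite{GoXi} for the stochastic Cahn--Hilliard equation. They add a drift which brings two solutions of an approximating equation together, remove the drift by Girsanov's theorem, and bound its cost uniformly in the approximation. For \eqref{swe} we have to couple two solutions which differ by an impulse at one point, say the origin. This is impossible at a fixed time, because the impulse creates a jump along the light cone, while the response to a square integrable drift is continuous. However, in a bounded window the free response to the impulse can be cancelled beyond the hyperbola $t^2-x^2=\tau$, by a drift acting below it, at a cost of order $\tau^{-1}\log(1/\tau)$. The region below the hyperbola has area of order $\tau\log(1/\tau)$, and by causality the equation can be solved there first. We freeze the coefficient in this region and let $\tau$ grow. This yields a uniform second derivative estimate for a lattice approximation, and the two logarithms in \eqref{dini} are the two just met.

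Three other classical ideas enter. Cells are replaced one at a time, as in Lindeberg's method. The error of freezing is absorbed into the quantity being estimated, as in the perturbation method for martingale problems \cite{BaPe09,StVa}. The drift is written down with the inclusion--exclusion formula of Smolyak \cite{Smo}.

Our second purpose is to show that some continuity assumption is needed. We construct a scalar coefficient $\sigma(t,u)$, bounded above and away from zero, for which uniqueness in law fails. This cannot happen for a scalar It\^o equation \cite[Exercise 7.3.3]{StVa}.

We use the following notation. The Euclidean norm of a vector or a matrix is $|\cdot|$, the centered Gaussian law with covariance $A$ is $\cN(A)$, and $a=\sigma\sigma^*$. On the half-plane and on the cone we put
$$G(t,x)=1_{\{|x|\le t\}},\qquad K_T=\{(t,x)\in\cO:\ t+|x|\le T\}.$$
On the cylinder we put $G(t,x)=\sum_{k\in\Z}1_{\{|x+k|\le t\}}$ and $K_T=[0,T]\times\R/\Z$. The compact sets $K_T$ exhaust $\cO$, and each contains the backward light cone in $\cO$ of each of its points. For a random field $v$, we write $\sigma(v)$ for the field $\sigma(t,x,v(t,x))$, and similarly for $a$ and $b$.

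Section \ref{sec-2} contains the uniqueness theorem, two applications and the construction of the coupling. The counterexample is given in Section \ref{sec-3}.

\section{Uniqueness in law for the case of H\"older or Dini-type coefficients}\label{sec-2}

In this section we prove that \eqref{swe} is weakly well-posed under \eqref{dini}. We first fix the notion of solution. Stochastic integrals are those of Walsh \cite{Wal}.

\begin{defn}
Let $w\in C(\cO;\R^d)$. A weak solution of \eqref{swe} with free part $w$ is a pair $(u,W)$ on a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\P)$, where $W$ is an $(\mathcal F_t)$-white noise on $\cO$ and $u$ is a continuous adapted field, such that for every $(t,x)\in\cO$
\begin{align}\label{mild}
u(t,x)=w(t,x)+\int_{\cO}G(t-s,x-y)\big\{b(u)\,dsdy+\sigma(u)\,W(ds,dy)\big\}\quad a.s.
\end{align}
\end{defn}

For the Cauchy problem, $w$ is given by d'Alembert's formula. We abbreviate the stochastic integral in \eqref{mild} to $G*(\sigma(u)W)$. Our assumptions are the following.\medskip

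{\bf (A1)}: $b$ and $\sigma$ are Borel, $\sigma$ is invertible, and $b,\sigma,\sigma^{-1}$ are bounded on compact subsets of $\cO\times\R^d$.\medskip

{\bf (A2)}: For all $T,R>0$ there is a concave nondecreasing $\omega:[0,\infty)\to[0,\infty)$ satisfying \eqref{dini} such that
$$|\sigma(t,x,u)-\sigma(t,x,v)|\le\omega(|u-v|),\qquad (t,x)\in K_T,\quad |u|,|v|\le R .$$

We speak of the \emph{uniform case} if, in addition, $b=0$ and there are $\lambda>0$ and one such $\omega$ for which
\begin{align}\label{unif}
\lambda I\le a(t,x,u)\le\lambda^{-1}I,\qquad |a(t,x,u)-a(t,x,v)|\le\omega(|u-v|)
\end{align}
hold for all values of the arguments. The main result reads as follows.

\begin{thm}\label{thm-main}
Suppose {\bf (A1)}--{\bf (A2)} hold, and let $w\in C(\cO;\R^d)$.\\
{\rm (i)} All weak solutions $(u,W)$ with free part $w$ have the same law.\\
{\rm (ii)} If $|b|+|\sigma|\le C_T(1+|u|)$ on $K_T\times\R^d$ for every $T$, a weak solution exists.\\
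{\rm (iii)} Consider the uniform case and let $T>0$, with $T\le1/4$ on the cylinder. There is $C=C(d,T,\lambda,\omega)$ with the following property. Let $u$ be the solution, and let $v=w+G*(\varsigma W)$ for a bounded predictable matrix field $\varsigma$. Then, for all $P_1,\dots,P_n\in K_T$ and $\rho_1,\dots,\rho_n\in\R^d$,
$$
\Big|\E e^{\ii\sum_l\rho_l\cdot u(P_l)}-\E e^{\ii\sum_l\rho_l\cdot v(P_l)}\Big|
\le C\Big(1+\sum_l|\rho_l|\Big)^3\,\E\int_{K_T}|\varsigma\varsigma^*-a(v)|\,dtdx .
$$
\end{thm}

In particular, if $v$ solves the equation with another bounded coefficient $\sigma'$, the right hand side in (iii) is at most a multiple of $\sup|\sigma'\sigma'^*-\sigma\sigma^*|$. The proof of the theorem follows Lemma \ref{lem-comp}. We first record two applications.

\begin{cor}
Under {\bf (A1)}--{\bf (A2)}, uniqueness in law also holds for the following equations.\\
{\rm (i)} The Cauchy problem for the damped equation, in which $\partial_t^2u$ is replaced by $\partial_t^2u+\kappa\partial_tu$ with $\kappa\in\R$.\\
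{\rm (ii)} The two-parameter It\^o equation
$$X_r=w(r)+\int_{[0,r]}b(r',X_{r'})\,dr'+\int_{[0,r]}\sigma(r',X_{r'})\,dW_{r'},\qquad r\in[0,\infty)^2 .$$
Here $X$ and the Brownian sheet $W$ are continuous and adapted to a filtration $(\mathcal F_r)$, and the increment of $W$ over $(r,r']$ is independent of $\mathcal F_{(r_1,\infty)}\vee\mathcal F_{(\infty,r_2)}$.
\end{cor}

\begin{proof}
(i) The field $v=e^{\kappa t/2}u$ solves \eqref{swe} with the coefficients
$$e^{\kappa t/2}b(t,x,e^{-\kappa t/2}v)+\kappa^2v/8,\qquad e^{\kappa t/2}\sigma(t,x,e^{-\kappa t/2}v),$$
which again satisfy {\bf (A1)}--{\bf (A2)}.

(ii) The isometry $r=(t+x,t-x)/\sqrt2$ maps the cone onto the quadrant and turns \eqref{mild} into the stated equation. Let $\mathcal G_t$ be generated by the $\mathcal F_r$ with $r_1+r_2\le\sqrt2\,t$. List finitely many grid squares lying above this line in lexicographic order. The increment of $W$ over each of them is independent of the $\sigma$-field generated by $\mathcal G_t$ and the earlier increments. Hence $W$ is a $(\mathcal G_t)$-white noise, and Theorem \ref{thm-main} applies.
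\end{proof}

\begin{rem}\label{rem-bc}
(i) Condition \eqref{dini} holds for $\omega(r)=r^\beta$ with any $\beta\in(0,1]$, and for moduli of order $(\log(1/r))^{-p}$ with $p>3$. No regularity in $(t,x)$ is needed.\\
(ii) A Dirichlet or Neumann boundary reflects the jump created by an impulse into the interior of the light cone, where our drift cannot cancel it. So we do not improve \cite{Han24} on an interval with such boundary conditions.
\end{rem}

We now introduce the approximating system. Until the end of Lemma \ref{lem-comp} we are in the uniform case and $T$ is as in Theorem \ref{thm-main} (iii). Constants $C$ depend only on $d,T,\lambda,\omega$. We fix a Borel function $\theta:K_T\to\R^d$ and $\Theta\ge1$ with $|\theta|\le\Theta$.

Let $h=1/N\le T$ with $N\in\mathbb N$. A site is a pair $z=(n,k)$ of integers, with $k$ taken modulo $N$ on the cylinder. Its time is $t_z=nh$ and its cell is $Q_z=(nh,(n+1)h]\times(kh,(k+1)h]$. We write $(n',k')\prec(n,k)$ if $n'<n$ and the distance from $k$ to $k'$ is at most $n-n'$. This is a strict partial order. Put
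$$\Lambda=\{z:\ Q_z\subset K_T\},\qquad \Gamma_z=\{z'\in\Lambda:\ z\prec z'\}.$$
The set $\Lambda$ is finite, and by the shape of $K_T$,
\begin{align}\label{convex}
z\prec z'\prec z'',\quad z,z''\in\Lambda\quad\Longrightarrow\quad z'\in\Lambda .
\end{align}
Let $\e=(h+\omega(h))^{1/4}$, and take $h$ so small that $\e^2\le\lambda$. For $z\in\Lambda$ put
$$a_z(u)=\e^2I+h^{-2}\int_{Q_z}a(t,x,u)\,dtdx,\qquad \theta_z=h^{-2}\int_{Q_z}\theta\,dtdx .$$
Then $a_z\ge\lambda I$, and $a_z$ has modulus $\omega$.

Let $\xi$ and $\xi_z$, $z\in\Lambda$, be independent with law $\cN(I)$. For $S\subset\Lambda$ and data $g=(g_z)_{z\in S}$, define recursively in time
$$U_z=g_z+\sum_{z'\in S,\ z'\prec z}\zeta_{z'},\qquad \zeta_z=h\,a_z(U_z)^{1/2}\xi_z,\qquad z\in S,$$
and set
$$\Phi_S(g)=\E\exp\Big(\ii\sum_{z\in S}\theta_z\cdot\zeta_z\Big).$$
Suppose $S$ is the disjoint union of $S'$ and $S''$, and no site of $S''$ precedes a site of $S'$. Then the system can be solved on $S'$ first, so that
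\begin{align}\label{markov}
\Phi_S(g)=\E\Big[\exp\Big(\ii\sum_{z\in S'}\theta_z\cdot\zeta_z\Big)\Phi_{S''}\Big(g+\sum_{z\in S'}\zeta_z1_{\Gamma_z}\Big)\Big].
\end{align}

For a bounded Borel function $F$ on $\R^d$, write $F^\e(m)=\E F(m+\e h\xi)$. The quantity to be estimated is the second order response to an impulse $m$ at the site $z$:
$$F_{z,g}(m)=e^{\ii\theta_z\cdot m}\Phi_{\Gamma_z}(g+m),\qquad M_z=\sup_{g,m}|\nabla^2F_{z,g}^\e(m)| .$$
Clearly $M_z\le C(\e h)^{-2}<\infty$. Let $\Gamma_z\subset S\subset\Lambda$ and apply \eqref{markov} with $S''=\Gamma_z$. The variables on $S\setminus\Gamma_z$ do not depend on the data on $\Gamma_z$. Therefore
\begin{align}\label{general}
\Psi(m)=e^{\ii\theta_z\cdot m}\Phi_S(g+m1_{\Gamma_z})\quad\text{satisfies}\quad\sup_m|\nabla^2\Psi^\e(m)|\le M_z .
\end{align}

The next lemma provides the drift of the coupling. Fix $z_0\in\Lambda$ and write $\Gamma=\Gamma_{z_0}$. We call $D\subset\Gamma$ a \emph{past set} if it contains all predecessors in $\Gamma$ of its elements. The set $D_j$ below is a dyadic version of the region under the hyperbola with $\tau=2^{-j}$. Let $L$ be the integer with $T<2^Lh\le2T$.

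\begin{lem}\label{lem-drift}
There are past sets $\Gamma=D_0\supset D_1\supset\dots\supset D_{2L}$, with $\#D_{2L}\le8$, and functions $\eta^j:\Gamma\to\R$ vanishing outside $D_j$, such that the following hold for $0\le j\le 2L$.\\
{\rm (i)} $h^2\#D_j\le C(j+1)2^{-j}$, and every $z\in D_j$ has at most $C2^{-j}h^{-2}$ predecessors in $\Gamma$.\\
{\rm (ii)} $\sum_{z'\in\Gamma,\,z'\prec z}\eta^j_{z'}=1$ for every $z\in\Gamma\setminus D_j$.\\
{\rm (iii)} $\sum_z|\eta^j_z|\le C(j+1)$ and $h^{-2}\sum_z|\eta_z^j|^2\le C(j+1)2^j$.
\end{lem}

\begin{proof}
Write $z\in\Gamma$ as $z_0+(n,k)$ with $|k|\le n$. On the cylinder $n<N/4$, so the order on $\Gamma$ is the same as in the plane. Put
$$p=\lfloor(n+k)/2\rfloor,\qquad q=\lfloor(n-k)/2\rfloor .$$
Then $0\le p,q<2^L$, and each pair $(p,q)$ comes from at most two sites. We call the site $z_0+(p+q,p-q)$ even. If $z'\preceq z$, then $p'\le p$ and $q'\le q$. The converse holds when $z'$ is even.

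Given $j$, put $\ell=2L-j$, $\alpha_+=\min(\ell,L)$ and $\alpha_-=\ell-\alpha_+$, so that $0\le\alpha_+-\alpha_-\le j$. Define
$$H_j=\bigcup_{\alpha=\alpha_-}^{\alpha_+}[0,2^{\alpha+1})\times[0,2^{\ell-\alpha+1}),\qquad D_j=\{z\in\Gamma:\ (p,q)\in H_j\}.$$
These are decreasing past sets, and $D_0=\Gamma$. Each rectangle accounts for at most $8\cdot2^\ell$ sites, and $H_{2L}$ is a single rectangle. Since $T^22^{-j}\le2^\ell h^2\le4T^22^{-j}$, we obtain (i) and $\#D_{2L}\le8$.

Let $\pi_\alpha$ be the uniform probability on the integers of $[2^\alpha,2^{\alpha+1})$, and let $\nu_\alpha=\delta_0-\pi_\alpha$. Consider the signed measure
\begin{align*}
\eta&=\delta_0\otimes\delta_0-\sum_{\alpha=\alpha_-}^{\alpha_+}\nu_\alpha\otimes\nu_{\ell-\alpha}+\sum_{\alpha=\alpha_-}^{\alpha_+-1}\nu_\alpha\otimes\nu_{\ell-1-\alpha}\\
&=\pi_{\alpha_+}\otimes\delta_0+\delta_0\otimes\pi_{\alpha_+}-\sum_{\alpha=\alpha_-}^{\alpha_+}\pi_\alpha\otimes\pi_{\ell-\alpha}+\sum_{\alpha=\alpha_-}^{\alpha_+-1}\pi_\alpha\otimes\pi_{\ell-1-\alpha}.
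\end{align*}
Set $\eta^j_z=\eta(\{(p,q)\})$ if $z\in\Gamma$ is even, and $\eta^j_z=0$ otherwise. By the second line, $\eta$ is carried by $H_j\setminus\{(0,0)\}$. Since $\nu_\alpha([0,p])=0$ for $p\ge2^{\alpha+1}$, the first line gives
$$\eta([0,p]\times[0,q])=1,\qquad (p,q)\notin H_j .$$
By \eqref{convex}, every even site between $z_0$ and $z\in\Gamma$ belongs to $\Gamma$. This proves (ii).

The second line consists of at most $2j+3$ probability measures with disjoint supports. Those in the two sums have squared $\ell^2$ norm at most $2^{1-\ell}$. The first two have squared norm $2^{-\ell}$ if $\ell\le L$. If $\ell>L$, they charge no site of $\Gamma$, because $p,q<2^L$. This proves (iii).
\end{proof}

The following uniform estimate is the core of the argument.

\begin{lem}\label{lem-hess}
For all sufficiently small $h$, we have $\max_{z\in\Lambda}M_z\le C\Theta^3$.
\end{lem}

\begin{proof}
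Fix $z_0$ and $g$, and write $F=F_{z_0,g}$. Since $F_{z_0,g}(m+\cdot)=e^{\ii\theta_{z_0}\cdot m}F_{z_0,g+m}$, it suffices to estimate $\nabla^2F^\e(0)$. The proof has three steps.

\noindent{\it Step 1:} We freeze the coefficient on a past set. Let $\gamma_z$, $z\in\Gamma$, be independent with law $\cN(\lambda h^2I)$, and independent of $(\xi_z)$. On $\Gamma$ define
$$\widetilde U_z=g_z+\sum_{z'\in\Gamma,\,z'\prec z}\widetilde\zeta_{z'},\qquad
\widetilde\zeta_z=h\big(a_z(\widetilde U_z)-\lambda I\big)^{1/2}\xi_z,\qquad
Y_z=\sum_{z'\in\Gamma,\,z'\prec z}\gamma_{z'} .$$
The variables $\widetilde U$ and $\widetilde\zeta$ depend neither on $m$ nor on $\gamma$. For a past set $D$ put
\begin{align*}
X^D(m)&=\Big(g+m+\sum_{z\in D}(\widetilde\zeta_z+\gamma_z)1_{\Gamma_z}\Big)\Big|_{\Gamma\setminus D},\\
\Sigma_D(m)&=\theta_{z_0}\cdot m+\sum_{z\in D}\theta_z\cdot(\widetilde\zeta_z+\gamma_z),\\
F_D(m)&=\E\big[e^{\ii\Sigma_D(m)}\Phi_{\Gamma\setminus D}(X^D(m))\big].
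\end{align*}
Thus $F_\emptyset=F$.

Suppose that $z\notin D$ and that $D'=D\cup\{z\}$ is also a past set. Then $z$ is minimal in $\Gamma\setminus D$, $\Gamma_z\subset\Gamma\setminus D'$, and $X^D_z(m)=\widetilde U_z+m+Y_z$. Given $(\xi_{z'},\gamma_{z'})_{z'\in D}$, the variable $\widetilde\zeta_z+\gamma_z$ has law $\cN(h^2a_z(\widetilde U_z))$. Using \eqref{markov} with $S'=\{z\}$, we find
\begin{align}\label{replace}
F_D(m)-F_{D'}(m)=\E\big[e^{\ii\Sigma_D(m)}B_z(m)\big],
\end{align}
where
$$B_z(m)=\int\Psi\,d\cN\big(h^2a_z(X^D_z(m))\big)-\int\Psi\,d\cN\big(h^2a_z(\widetilde U_z)\big)$$
and $\Psi(y)=e^{\ii\theta_z\cdot y}\Phi_{\Gamma\setminus D'}(X^D(m)+y1_{\Gamma_z})$. Note that $B_z(m)$ is a bounded function of $X^D(m)$ and $\widetilde U$ only.

For matrices $A_0,A_1\ge\e^2I$ and $A_s=(1-s)A_0+sA_1$, Gaussian interpolation gives
$$\frac{d}{ds}\int\Psi\,d\cN(h^2A_s)=\frac{h^2}2\int{\rm Tr}\big[(A_1-A_0)\nabla^2\Psi^\e\big]\,d\cN\big(h^2(A_s-\e^2I)\big).$$
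Hence $|B_z(m)|\le h^2M_z\,\omega(|m+Y_z|)$ by \eqref{general}. By concavity, $\omega(s)\le(1+s/r)\omega(r)$ for all $s\ge0$ and $r>0$. Therefore
\begin{align}\label{Bz}
\|B_z(m)\|_{L^2(\P)}\le h^2M_z\,\omega(r)\Big(1+\frac{|m|+\|Y_z\|_{L^2(\P)}}{r}\Big),\qquad r>0 .
\end{align}

\noindent{\it Step 2:} We differentiate in $m$ by a change of measure. Let $j_0$ be the least integer $j\ge0$ with $2^j\ge\Theta^2(j+1)$. This inequality then holds for all $j\ge j_0$, and $(j_0+1)2^{j_0}\le C\Theta^3$. Take $h$ so small that $j_0\le2L$.

Let $j_0\le j\le2L$, let $D\supset D_j$ be a past set, and let
$$J(m)=\E\big[e^{\ii\Sigma_D(m)}H(X^D(m),\widetilde U)\big]$$
with $H$ bounded and Borel. By Lemma \ref{lem-drift} (ii), the field $X^D(m+m')$ built from $\gamma$ \emph{coincides} with the field $X^D(m)$ built from $\gamma+\eta^jm'$. The corresponding phases differ by $\vartheta\cdot m'$, where $\vartheta=\theta_{z_0}-\sum_z\eta^j_z\theta_z$. Put
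$$\Xi=\frac1{\lambda h^2}\sum_z\eta^j_z\gamma_z,\qquad \varkappa^2=\frac1{\lambda h^2}\sum_z|\eta^j_z|^2,$$
so that $\Xi$ has law $\cN(\varkappa^2I)$. Since $\gamma$ is independent of $(\widetilde U,\widetilde\zeta)$, the Cameron--Martin formula yields
$$J(m+m')=\E\Big[e^{\ii\Sigma_D(m)}H(X^D(m),\widetilde U)\exp\Big((\Xi+\ii\vartheta)\cdot m'-\frac{\varkappa^2|m'|^2}2\Big)\Big].$$
By Lemma \ref{lem-drift} (iii) and $j\ge j_0$, we have $\varkappa^2+|\vartheta|^2\le C(j+1)2^j$. Differentiating twice at $m'=0$ and applying the Cauchy--Schwarz inequality, we obtain
\begin{align}\label{girsanov}
|\nabla^2J(m)|\le C(j+1)2^j\,\|H(X^D(m),\widetilde U)\|_{L^2(\P)} .
\end{align}

\noindent{\it Step 3:} We sum over the scales. Write
$$F=F_{D_{j_0}}+\sum_{j=j_0+1}^{2L}(F_{D_j}-F_{D_{j-1}})+(F_\emptyset-F_{D_{2L}}).$$
For the first term, \eqref{girsanov} gives $|\nabla^2F_{D_{j_0}}|\le C\Theta^3$.

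To pass from $D_j$ to $D_{j-1}$, add the sites one at a time in order of nondecreasing time. All intermediate sets are past sets containing $D_j$. So \eqref{girsanov} applies to each difference \eqref{replace}. For the added sites, $\|Y_z\|_{L^2(\P)}\le C2^{-j/2}$ by Lemma \ref{lem-drift} (i). Use \eqref{Bz} with $r=2^{-j/2}$ and average over $m=\e h\xi$. Since $h\le C2^{-j/2}$, this gives
$$|\nabla^2(F_{D_j}-F_{D_{j-1}})^\e(0)|\le C(j+1)2^j\omega(2^{-j/2})\,h^2\sum_{z\in D_{j-1}}M_z .$$

The last term $F_*=F_\emptyset-F_{D_{2L}}$ is a sum of at most eight differences \eqref{replace}. By \eqref{Bz} with $r=h$,
$$|F_*(m)|\le Ch^2\omega(h)(1+|m|/h)\max_{z\in\Gamma}M_z .$$
Since $\nabla^2F_*^\e(0)=(\e h)^{-2}\E[(\xi\xi^*-I)F_*(\e h\xi)]$ and $\omega(h)\le\e^4$, we get
$$|\nabla^2F_*^\e(0)|\le C\e^2\max_{z\in\Gamma}M_z .$$

For $\mu>0$, let $M=\max_ze^{\mu t_z}M_z<\infty$. We have $h^2\sum_{n\ge1}(2n+1)e^{-\mu nh}\le3\mu^{-2}$. Together with Lemma \ref{lem-drift} (i), this shows
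$$h^2\sum_{z\in D_{j-1}}e^{-\mu(t_z-t_{z_0})}\le C\min\{(j+1)2^{-j},\mu^{-2}\}.$$
Multiply the three estimates by $e^{\mu t_{z_0}}$ and take the supremum over $g$ and $z_0$. The result is
$$M\le Ce^{\mu T}\Theta^3+CM\Big(\e^2+\sum_{j\ge1}(j+1)\,\omega(2^{-j/2})\min\{j+1,2^j\mu^{-2}\}\Big).$$
Condition \eqref{dini} is equivalent to $\sum_j(j+1)^2\omega(2^{-j/2})<\infty$. So the last series tends to $0$ as $\mu\to\infty$, by dominated convergence. For a suitable $\mu=\mu(d,T,\lambda,\omega)$ and all small $h$, the second term on the right is therefore at most $M/2$. The lemma follows.
\end{proof}

We next compare the lattice system with an arbitrary It\^o field. Write $\Phi^h(w)=\Phi_\Lambda(g)$, where $g_z$ is the value of $w$ at the center of $Q_z$. The function $\Phi^h$ is determined by $a$, $\theta$, $T$, $\omega$ and $h$, and it involves only finitely many values of $w$.

\begin{lem}\label{lem-comp}
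Let $w$ be an $\mathcal F_0$-measurable continuous field, let $\varsigma$ be bounded and predictable, and put $v=w+G*(\varsigma W)$ and $Z(\theta)=\int_{K_T}\theta\cdot\varsigma\,dW$. Then
$$\limsup_{h\to0}\E\Big|\E\big[e^{\ii Z(\theta)}\,\big|\,\mathcal F_0\big]-\Phi^h(w)\Big|\le C\Theta^3\,\E\int_{K_T}|\varsigma\varsigma^*-a(v)|\,dtdx .$$
\end{lem}

\begin{proof}
Take $(\xi_z)$ independent of $\mathcal F$, and let $\mathcal G_t$ be generated by $\mathcal F_t$ and the $\xi_z$ with $t_z+h\le t$. Put
$$Z_z(t)=\int_{Q_z\cap\{s\le t\}}\varsigma\,dW,\qquad \widehat\zeta_z=Z_z(t_z+h)+\e h\xi_z,\qquad \widehat U_z=g_z+\sum_{z'\in\Lambda,\,z'\prec z}\widehat\zeta_{z'},$$
and
$$V_n=\exp\Big(\ii\sum_{t_z<nh}\theta_z\cdot\widehat\zeta_z\Big)\,\Phi_{\{z\in\Lambda:\,t_z\ge nh\}}\Big(g+\sum_{t_z<nh}\widehat\zeta_z1_{\Gamma_z}\Big).$$
Then $V_0=\Phi^h(w)$, and $V_n=\exp(\ii\sum_z\theta_z\cdot\widehat\zeta_z)$ for $nh\ge T$. The last sum converges to $Z(\theta)$ in $L^2(\P)$ as $h\to0$, because the cell averages of $\theta$ converge to $\theta$ in $L^2$ and $\e\to0$.

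Let $\Lambda_n=\{z\in\Lambda:t_z=nh\}$. We can write $V_{n+1}=\Psi_n((\widehat\zeta_z)_{z\in\Lambda_n})$, where $\Psi_n$ is a $\mathcal G_{nh}$-measurable random function. In each single variable, $\Psi_n$ has the form \eqref{general}, up to a factor of modulus one. For $nh\le t\le(n+1)h$ define
$$f(t,\cdot)=\Psi_n*\bigotimes_{z\in\Lambda_n}\cN\Big(\e^2h^2I+\int_{Q_z\cap\{s>t\}}a(s,x,\widehat U_z)\,dsdx\Big).$$
This is a smooth function of $y=(y_z)_{z\in\Lambda_n}$ and of the covariances, and the covariances are absolutely continuous in $t$. By \eqref{general}, $|\nabla_{y_z}^2f|\le M_z$. By \eqref{markov}, $f(nh,0)=V_n$. At $t=(n+1)h$, the value $f(t,(Z_z(t))_z)$ is the average of $V_{n+1}$ over $(\xi_z)_{z\in\Lambda_n}$.

The martingales $Z_z$ are mutually orthogonal, so only the diagonal blocks of the Hessian appear in It\^o's formula:
$$\E[V_{n+1}|\mathcal G_{nh}]-V_n=\frac12\sum_{z\in\Lambda_n}\E\Big[\int_{Q_z}{\rm Tr}\big[\big(\varsigma\varsigma^*-a(s,x,\widehat U_z)\big)\nabla^2_{y_z}f\big]\,dsdx\,\Big|\,\mathcal G_{nh}\Big].$$
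Summing over $n$ and using Lemma \ref{lem-hess}, we obtain
$$\E\Big|\E\big[e^{\ii\sum_z\theta_z\cdot\widehat\zeta_z}\big|\mathcal F_0\big]-\Phi^h(w)\Big|\le C\Theta^3\sum_{z\in\Lambda}\E\int_{Q_z}|\varsigma\varsigma^*-a(s,x,\widehat U_z)|\,dsdx .$$

For $(s,x)\in Q_z$, the cells of the predecessors of $z$ in $\Lambda$ differ from the backward light cone of $(s,x)$ by a set of area $O(h)$. Hence, uniformly in $z$ and $(s,x)$,
$$\E\big|(\widehat U_z-g_z)-(v-w)(s,x)\big|^2=O(h+\e^2).$$
Moreover, $w$ is uniformly continuous on $K_T$, and $a$ is bounded with modulus $\omega$. So $a(s,x,\widehat U_z)$ may be replaced by $a(v)$, with an error which tends to $0$.
\end{proof}

We shall also use the classical compactness argument of Skorokhod \cite{Sko}, in the following form. The noise is identified with its Brownian sheet.\medskip

{\bf (S)}: Let $v^n=w+G*(\varsigma^nW)$ with $\varsigma^n$ predictable and uniformly bounded. Then $(v^n,W)$ is tight for locally uniform convergence. If $\sigma$ is bounded, Borel and continuous in $u$, and $\E\int_{K_T}|\varsigma^n-\sigma(v^n)|^2\to0$ for all $T$, then every limit point is a weak solution with $b=0$.\medskip

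Indeed, the Burkholder inequality bounds the $p$-th moments of the increments of $v^n-w$ between $P,P'\in K_T$ by a multiple of $|P-P'|^{p/2}$, which gives tightness. In a Skorokhod representation, the integrands $\sigma(v^n)$ converge in $L^2(\Omega\times K_T)$. The stochastic integrals then converge as well, as one sees by replacing each integrand by its averages over the preceding cells of a fixed fine grid.

\begin{proof}[Proof of Theorem \ref{thm-main}]
{\it Step 1:} We begin with the uniform case. For a solution $(u,W)$, write $Z(\theta)=\int\theta\cdot\sigma(u)\,dW$. Lemma \ref{lem-comp} with $\varsigma=\sigma(u)$ gives
\begin{align}\label{limit}
\E e^{\ii Z(\theta)}=\lim_{h\to0}\Phi^h(w)
\end{align}
for all bounded Borel $\theta$ on $K_T$. The right hand side does not depend on the solution. Take $\theta=\sum_l\rho_lG(P_l-\cdot)$ and apply the lemma to $v$ as well. This proves (iii).

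On the half-plane and on the cone, $T$ is arbitrary, so \eqref{limit} determines the law of $Z$. On the cylinder, suppose the law of $Z$ is determined up to time $t_0$. After $t_0$, the field $u$ solves the equation with the $\mathcal F_{t_0}$-measurable continuous free part $w'=w+G*(1_{\{s\le t_0\}}\sigma(u)W)$. Let $\theta'$ be carried by $\{t\le t_0\}$ and $\theta$ by $\{t_0<t\le t_0+1/4\}$. Lemma \ref{lem-comp}, shifted in time, gives
$$\E e^{\ii Z(\theta')+\ii Z(\theta)}=\lim_{h\to0}\E\big[e^{\ii Z(\theta')}\Phi^h(w')\big].$$
So the law of $Z$ is determined up to time $t_0+1/4$, and by induction for all times.

In all three cases, $u$ is a functional of $Z$, and $W$ is the integral of the bounded predictable functional $\sigma^{-1}(u)$ against $Z$. Approximating this functional by elementary ones, we see that the law of $(u,W)$ is determined.

\noindent{\it Step 2:} We prove (i) by localization. Let $(u,W)$ be a solution, and fix $T>0$ and $R>\max_{K_T}|w|$. Put
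$$\tau=T\wedge\inf\{t:\ |u(t,x)|\ge R\ \text{for some }x\text{ with }(t,x)\in K_T\},$$
and $K^\tau=K_T\cap\{t\le\tau\}$. The field $\phi=1_{K^\tau}\sigma^{-1}(u)b(u)$ is bounded and has compact support. By Girsanov's theorem, $\widetilde W=W+\phi\,dtdx$ is a white noise under an equivalent probability $\Q$, and
\begin{align}\label{density}
\frac{d\P}{d\Q}=\exp\Big(\int\phi\cdot d\widetilde W-\frac12\int|\phi|^2\,dtdx\Big).
\end{align}
Let $\Pi_R$ be the projection onto the ball of radius $R$. Define $\sigma_R(t,x,u)=\sigma(t,x,\Pi_Ru)$ on $K_T$, and $\sigma_R=I$ elsewhere. This coefficient, with zero drift, belongs to the uniform case.

We continue $u$ beyond $\tau$ as follows. Define $v^n=w+G*(\varsigma^n\widetilde W)$, where $\varsigma^n=\sigma_R(u)$ for $t\le\tau$, and for $t>\tau$
$$\varsigma^n(t,x)=\sigma_R\Big(t,x,\ w(t,x)+\int_{\{s\le t-1/n\}}G(t-s,x-y)\,\varsigma^n(s,y)\,\widetilde W(ds,dy)\Big).$$
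This is an explicit recursion over time intervals of length $1/n$. We have $v^n=u$ on $K^\tau$, and the last argument of $\sigma_R$ differs from $v^n(t,x)$ by $O(1/n)$ in $L^2(\Q)$. So {\bf (S)} applies.

Take a limit point $(v,\widetilde W,u,\tau)$ in law of $(v^n,\widetilde W,u,\tau)$ under $\Q$. Then $(v,\widetilde W)$ solves the equation with coefficient $\sigma_R$ and no drift, and its law is determined by Step 1. Furthermore $v=u$ on $K^\tau$, so $\tau$ is also the corresponding exit time of $v$. Hence the $\Q$-law of $(\tau,u|_{K^\tau},\widetilde W)$ is determined. The field $\phi$ is a predictable functional of the stopped field. By \eqref{density}, the $\P$-law of $(\tau,u|_{K^\tau},W)$ is determined too. As $u$ is continuous, almost surely $\tau=T$ for large $R$. Letting $R\to\infty$ and then $T\to\infty$ proves (i).

\noindent{\it Step 3:} It remains to prove (ii). For $R\in\mathbb N$, truncate $\sigma$ as above with $T=R$, and replace $b$ by $1_{K_R}b(t,x,\Pi_Ru)$. The recursion of Step 2 with $\tau=0$, followed by {\bf (S)} and Girsanov's theorem, gives a solution $(u^R,W^R)$ of the truncated equation. Under linear growth, the Burkholder and Gronwall inequalities and Kolmogorov's criterion yield
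$$\sup_R\E\max_{K_T}|u^R|<\infty,\qquad T>0 .$$
Step 2 used the equation only on $K^\tau$. So, for large $R\le R'$, the laws of $(u^R,W^R)$ and $(u^{R'},W^{R'})$ on $K_T$ agree until the level $R$ is reached. These laws therefore converge in total variation on every $K_T$. The limits are consistent and define a weak solution. Indeed, the drift term passes to the limit by the convergence in total variation, and the stochastic integral does so as in {\bf (S)}, after truncation.
\end{proof}

\section{Nonuniqueness for the case of bounded measurable coefficients}\label{sec-3}

In this section we show that {\bf (A2)} cannot simply be dropped. We take $d=1$, $b=0$ and $w=0$ on the half-plane. The coefficient will depend on $u$ only in thin horizontal strips which accumulate at $t=0$. The solution in one strip averages many independent pieces of the strip below. In this way, a choice between strong and weak noise survives through infinitely many scales.

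\begin{thm}\label{thm-non}
There are a constant $C$ and a Borel function $\sigma:[0,\infty)\times\R\to[1,C]$ for which \eqref{swe}, with coefficient $\sigma(t,u)$, $b=0$ and zero initial data, has two weak solutions with different laws. Moreover, for every $t_0>0$, $\sigma$ is Lipschitz continuous in $u$ uniformly in $t\ge t_0$.
\end{thm}

\begin{proof}
Let $\delta\in(0,1/4]$, to be chosen below, and put
$$t_n=\delta^n,\qquad J_n=(t_n,(1+\delta^2)t_n],\qquad n\ge1 .$$
Let $\psi:\R\to[0,1]$ be smooth, with $\psi(u)=0$ for $|u|\le1$ and $\psi(u)=1$ for $|u|\ge2$. Define
$$\psi_n(u)=\psi(\delta^{2/5}u/t_n),\qquad \sigma(t,u)^2=1+\delta^{-4}\sum_{n\ge1}1_{J_n}(t)\psi_n(u).$$
This coefficient has the stated bounds and regularity.

For $N\ge2$ and $\iota\in\{0,1\}$, replace $\psi_n$ by the constant $\iota$ for all $n\ge N$. The new coefficient is globally Lipschitz in $u$. Picard iteration gives a solution $u=u^{N,\iota}$ whose value at any point is measurable with respect to the noise in the backward light cone of that point. In Steps 1 and 2, $\psi_n$ and $\sigma$ denote the modified functions.

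\noindent{\it Step 1:} We estimate two moments. Let $n<N$, $t\in J_n$ and $x\in\R$, and let $\Delta$ be the backward light cone of $(t,x)$. Its area is at most $4t_n^2$. Let $\Delta_l$ be its part with time in $J_l$. Then
$$|\Delta_n|\le\delta^4t_n^2,\qquad \delta^3t_n^2\le|\Delta_{n+1}|\le4\delta^3t_n^2,\qquad \sum_{l\ge n+2}|\Delta_l|\le8\delta^4t_n^2 .$$
Let $A\in[0,1]$ be the average of $\psi_{n+1}(u)$ over $\Delta_{n+1}$, and put $\rho=\E A$. The variable $u(t,x)$ is the terminal value of a martingale with quadratic variation $V=\int_\Delta\sigma(u)^2$, and
$$\delta^{-1}A\le V/t_n^2\le13+4\delta^{-1}A .$$
The values of $u$ at two points of $\Delta_{n+1}$ are independent if the horizontal distance between the points exceeds $4t_{n+1}$. The points of $\Delta_{n+1}$ within this distance of a given one occupy an area of at most $8\delta^4t_n^2$. Hence ${\rm Var}(A)\le8\delta$. By the It\^o isometry and the Burkholder inequality, there is an absolute constant $C_0\ge1$ such that
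\begin{align}\label{moments}
\E u(t,x)^2\ge\delta^{-1}\rho\,t_n^2,\qquad \E u(t,x)^4\le C_0\delta^{-2}(\rho^2+\delta)\,t_n^4 .
\end{align}

\noindent{\it Step 2:} We show that both regimes persist. Put $c=1/(8C_0)$, and fix $\delta$ so small that
$$\delta^{1/2}<c,\qquad 2C_0\delta^{3/5}\le\delta^{1/2},\qquad 8\delta^{1/5}\le c .$$
If $\rho\le\delta^{1/2}$, then \eqref{moments} and Markov's inequality give
$$\E\psi_n(u(t,x))\le\delta^{8/5}t_n^{-4}\,\E u(t,x)^4\le2C_0\delta^{3/5}\le\delta^{1/2}.$$
If $\rho\ge c$, then $\frac12\E u(t,x)^2\ge4\delta^{-4/5}t_n^2$, and the Paley--Zygmund inequality gives
$$\E\psi_n(u(t,x))\ge\P\Big(u(t,x)^2\ge\frac12\E u(t,x)^2\Big)\ge\frac{\rho^2}{4C_0(\rho^2+\delta)}\ge c .$$
Both implications hold at every point of $J_n\times\R$. Starting from $\psi_N=\iota$ and descending in $n$, we conclude that for $t\in J_1$ and all $N\ge2$,
\begin{align}\label{phases}
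\E\psi_1(u^{N,0}(t,0))\le\delta^{1/2}<c\le\E\psi_1(u^{N,1}(t,0)).
\end{align}

\noindent{\it Step 3:} We let $N\to\infty$. The modified coefficients are uniformly bounded and agree with the original $\sigma$ for $t>2t_N$. By {\bf (S)}, each of the sequences $(u^{N,0},W)$ and $(u^{N,1},W)$ has a limit point which is a weak solution with coefficient $\sigma$. Since $\psi_1$ is bounded and continuous, \eqref{phases} passes to the limit. The two solutions therefore have different laws.
\end{proof}

\begin{rem}
The coefficient in Theorem \ref{thm-non} satisfies {\bf (A1)}, but it has no modulus of continuity in $u$ which is uniform as $t\to0$. Theorems \ref{thm-main} and \ref{thm-non} leave open the case of nondegenerate coefficients which are uniformly continuous in $u$ but violate \eqref{dini}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ArThWa} M. Arnaudon, A. Thalmaier and F.-Y. Wang, Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below, {\it Bull. Sci. Math.} 130 (2006).

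\bibitem{BaPe09} R. F. Bass and E. A. Perkins, A new technique for proving uniqueness for martingale problems, {\it Ast\'erisque} 327 (2009).

\bibitem{BaPe12} R. F. Bass and E. A. Perkins, Uniqueness in law for parabolic SPDEs and infinite-dimensional SDEs, arXiv:1102.5257.

\bibitem{Cab} E. M. Caba\~na, The vibrating string forced by white noise, {\it Z. Wahrsch. Verw. Gebiete} 15 (1970).

\bibitem{Cai} R. Cairoli, Sur une \'equation diff\'erentielle stochastique, {\it C. R. Acad. Sci. Paris S\'er. A} 274 (1972).

\bibitem{CaNu} R. Carmona and D. Nualart, Random non-linear wave equations: smoothness of the solutions, {\it Probab. Theory Related Fields} 79 (1988).

\bibitem{GLMNS} A. Gomez, J. J. Lee, C. Mueller, E. Neuman and M. Salins, On uniqueness and blowup properties for a class of second order SDEs, {\it Electron. J. Probab.} 22 (2017).

\bibitem{GoXi} L. Gouden\`ege and B. Xie, Ergodicity of stochastic Cahn--Hilliard equations with logarithmic potentials driven by degenerate or nondegenerate noises, {\it J. Differential Equations} 269 (2020); arXiv version, January 2021.

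\bibitem{Han22} Y. Han, Exponential ergodicity of stochastic heat equations with H\"older coefficients, arXiv:2211.08242.

\bibitem{Han24} Y. Han, Stochastic wave equation with H\"older noise coefficient: well-posedness and small mass limit, {\it J. Funct. Anal.} 286 (2024), 110224.

\bibitem{Han26a} Y. Han, Stochastic heat equation with nondegenerate H\"older diffusion coefficient: uniqueness below the three-fourth threshold, arXiv:2608.01279.

\bibitem{Han26b} Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime, arXiv:2611.07310.

\bibitem{KuSc} A. Kulik and M. Scheutzow, Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach, {\it Ann. Probab.} 48 (2020).

\bibitem{MuMyPe} C. Mueller, L. Mytnik and E. Perkins, Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-H\"older diffusion coefficients, {\it Ann. Probab.} 42 (2014).

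\bibitem{MyPe} L. Mytnik and E. Perkins, Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case, {\it Probab. Theory Related Fields} 149 (2011).

\bibitem{Sko} A. V. Skorokhod, {\it Studies in the Theory of Random Processes}, Addison-Wesley, 1965.

\bibitem{Smo} S. A. Smolyak, Quadrature and interpolation formulas for tensor products of certain classes of functions, {\it Dokl. Akad. Nauk SSSR} 148 (1963).

\bibitem{StVa} D. W. Stroock and S. R. S. Varadhan, {\it Multidimensional Diffusion Processes}, Springer, 1979.

\bibitem{Wal} J. B. Walsh, An introduction to stochastic partial differential equations, in {\it Lecture Notes in Math.} 1180, Springer, 1986.

\bibitem{Wan} F.-Y. Wang, {\it Harnack Inequalities for Stochastic Partial Differential Equations}, Springer, 2013.

\bibitem{Yeh} J. Yeh, Existence of weak solutions to stochastic differential equations in the plane with continuous coefficients, {\it Trans. Amer. Math. Soc.} 290 (1985).

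\end{thebibliography}

\end{document}
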